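\documentclass[11pt]{amsart}
\usepackage{amssymb}
\swapnumbers
\theoremstyle{plain}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}[Lemma]{Proposition}
\newtheorem*{ThmA}{Theorem A}
\newtheorem*{ThmB}{Theorem B}
\newtheorem*{ThmC}{Theorem C}
\newtheorem*{ThmAone}{Theorem A1}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\TT}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\fr}{\operatorname{fr}}
\newcommand{\gir}{\operatorname{gir}}

\title{Maximizing measures of typical $C^r$ potentials are linearly recurrent.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider any expanding map, Axiom~A diffeomorphism or smooth Axiom~A flow, in any dimension, and any finite $r$. We prove that a prevalent $C^r$ function has a unique maximizing measure, carried either by a periodic orbit or by a linearly recurrent subshift which is a finite extension of an odometer (suspended, in the case of flows). The same holds for prevalent $C^r$ perturbations of any fixed H\"older function. In that setting we identify exactly which supports occur: they are the minimal sets on which every H\"older function is H\"older cohomologous to a constant. The main step is a rigidity theorem, in the spirit of Katok's conjecture, which says that every such subshift is linearly recurrent.
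\end{abstract}

\maketitle

\section*{Introduction.}

Let $X$ be a compact subset of a closed manifold $M$ and let $T:X\to X$ be a Lipschitz map. For a continuous function $A:X\to\R$ put
$$
m(A)=\max\Big\{\int A\,d\nu\ \Big|\ \nu\text{ is a $T$-invariant probability}\Big\}.
$$
The measures attaining this maximum are called \emph{maximizing}. We study them when $T$ is hyperbolic and $A$ is typical with respect to perturbations with many derivatives.

Write $I=\Z$ if $T$ is a bi-Lipschitz homeomorphism, and $I=\N=\{0,1,\dots\}$ otherwise. We call $(X,T)$ \emph{hyperbolic} if there are $C,\rho>0$ and $0<\lambda<1$ such that:
\begin{itemize}
\item[(H1)] if $d(T^ix,T^iy)\le\rho$ for all $i\in I$ with $|i|\le n$, then $d(x,y)\le C\lambda^n$;
\item[(H2)] for small $\delta$, every $\delta$-pseudo-orbit $(x_i)$ of period $n$ admits a point $z=T^nz$ in $X$ with $d(T^iz,x_i)\le C\delta$ for all $i$.
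\end{itemize}
Expanding maps and non-wandering sets of Axiom~A diffeomorphisms, of class $C^1$, are hyperbolic in this sense (cf.~\cite{KH}).

Hunt and Ott \cite{HO} and Yuan and Hunt \cite{YH} conjectured that the maximizing measure of a typical smooth function is periodic. This parallels Ma\~n\'e's conjecture \cite{M2} for Lagrangians. Contreras, Lopes and Thieullen \cite{CLT} proved it in a closed subspace of the H\"older functions. Contreras \cite{C} proved it for Lipschitz functions over expanding maps, and Huang, Lian, Ma, Xu and Zhang \cite{H1,H2} reached $C^1$ functions and Axiom~A systems. For typicality in the sense of measure, see Bochi and Zhang \cite{BZ}, and Hao, Koval and Li \cite{HKL}, who treat Lipschitz functions on subshifts of finite type.

The proofs of genericity add a penalty for the distance to a periodic orbit, and in higher regularity this penalty is too weak to pay for closing the orbit. For $r\ge2$, the general results that we know of concern expanding maps of the circle. There Gao and Shen \cite{GS} obtained zero entropy, and Gao, Shen and Zhang \cite{GSZ} obtained periodicity for analytic and for generic maps. Our result holds for every hyperbolic system and every finite $r$.

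A subshift is \emph{linearly recurrent} \cite{DHS} if there is $C$ such that, for all $\ell$, each of its words of length $C\ell$ contains all of its words of length $\ell$. It then has $O(\ell)$ words of length $\ell$, which is the slowest growth possible for an infinite minimal subshift. An \emph{odometer} is the map $x\mapsto x+1$ on a group $\varprojlim\Z/q_n\Z$, where $q_n\mid q_{n+1}$ and $q_n\to\infty$.

\begin{ThmA}
Let $(X,T)$ be hyperbolic and let $r\ge1$ be an integer. There is a compactly supported probability $\PP$ on $C^r(M)$ with the following property. For every H\"older function $A_0:X\to\R$ and $\PP$-almost every $g$, the function $A=A_0+g$ has a unique maximizing measure $\mu$, and:
\begin{itemize}
\item[{\rm[1]}] either $\supp\mu$ is a periodic orbit, or it is conjugate to a linearly recurrent subshift and factors onto an odometer with fibres of bounded cardinality;
\item[{\rm[2]}] there are $C,c>0$ such that, for all large $n$, the average of $A$ on some periodic orbit of period at most $n$ is at least $m(A)-Ce^{-cn}$.
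\end{itemize}
In particular these properties are prevalent in $C^r(M)$, in the sense of \cite{HSY}.
\end{ThmA}

For an arbitrary H\"older function, Bressaud and Quas \cite{BQ} showed that the error in [2] decays faster than any power of $n$, and that it need not decay exponentially.

Theorem~A does not settle the periodicity conjecture for $r\ge2$: we do not decide whether the second alternative in [1] can be discarded when $A_0$ is itself smooth. In the generality of the theorem it cannot, and we can say precisely which sets appear. Call a minimal set $K$ \emph{cohomology free} if every H\"older function on $K$ has the form $u\circ T-u+c$, with $u$ H\"older (of some exponent) and $c$ constant. Periodic orbits are the obvious examples.

\begin{ThmB}
Let $(X,T)$ be hyperbolic.
\begin{itemize}
\item[{\rm[1]}] In Theorem A, the set $\supp\mu$ is almost surely cohomology free.
\item[{\rm[2]}] Conversely, let $K\subset X$ be cohomology free. There is a H\"older function $A_0$ such that, for every $g$ of small Lipschitz norm, $A_0+g$ has a unique maximizing measure, and its support is $K$.
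\item[{\rm[3]}] The doubling map and the Smale horseshoe contain infinite cohomology free sets.
\end{itemize}
\end{ThmB}

Katok \cite{K} conjectured that a smooth flow for which every smooth function is smoothly cohomologous to a constant must be a Diophantine linear flow on a torus. The link between Theorems A and B is a rigidity statement of the same kind for subshifts.

\begin{ThmC}
Every infinite cohomology free subshift is linearly recurrent, and factors onto an odometer with fibres of bounded cardinality.
\end{ThmC}

Theorem C has no hypothesis on entropy or complexity. Earlier work goes from a renormalization structure to the cohomology. See Trevi\~no \cite{Tr} for the H\"older cohomological equation, and Berth\'e and Cecchi Bernales \cite{BC} for the relation between coboundaries, rational frequencies and eigenvalues.

The proofs have three steps. First, $m$ is convex, so it has bounded second differences at almost every point. Therefore a measure which is almost maximizing has almost the same statistics as $\mu$. Second, periodic orbits close to $\supp\mu$ have rational statistics, and the estimate is sharp enough to make these rationals equal. Third, this equality forces the graph of words of $\supp\mu$ to contain a large tree. If its shortest cycle were too long at one scale, the number of words would grow like a tower of exponentials along the following scales, which is impossible.

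\bigskip
\noindent{\bf Axiom A flows.}
\medskip

The method also works in continuous time. For instance, it applies to the geodesic flow of every closed manifold of negative curvature.

\begin{ThmAone}
Let $\phi_t$ be a $C^\infty$ Axiom A flow on $M$ and let $r\ge1$ be an integer. There is a compactly supported probability $\PP$ on $C^r(M)$ such that, for every H\"older $A_0$ and $\PP$-almost every $g$, the function $A_0+g$ has a unique maximizing measure. Its support is an equilibrium, a closed orbit, or a suspension of an infinite cohomology free subshift. This subshift has the properties in Theorem~C.
\end{ThmAone}

In \S\ref{growth} we construct $\PP$ and prove the estimate of the first step. In \S\ref{graphs} we give the combinatorial argument, and in \S\ref{free} we deduce Theorem~C. The consequences of shadowing are collected in \S\ref{shadow}. Theorems A and B[1] are proved in \S\ref{main}, the rest of Theorem~B in \S\ref{locked}, and Theorem~A1 in \S\ref{flows}. The letter $C$ denotes constants which may change from line to line.

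\section{Prevalent quadratic growth.}\label{growth}

Embed $M$ smoothly in a torus $\TT^N$. We use the distance of $\TT^N$, which is equivalent to that of $M$. Put $k=r+2N+2$. Let $\cG$ be the set of $A\in C^0(X)$ for which there are an invariant probability $\mu$ and a constant $C$ such that
\begin{equation}\label{quad}
\Big|\int\varphi\,d\nu-\int\varphi\,d\mu\Big|\le C\,\|\varphi\|_{C^k}\Big(m(A)-\int A\,d\nu\Big)^{1/2}
\end{equation}
for all invariant probabilities $\nu$ and all $\varphi\in C^k(\TT^N)$. Taking $\nu$ maximizing, we see that $\mu$ is the unique maximizing measure. For fixed $C$ the condition is closed, by compactness of the set of invariant probabilities. Hence $\cG$ is Borel.

Prevalent uniqueness is a theorem of Morris \cite{Mo}, and the next proposition is a quantitative version of it. Second differences of the critical value were used in a related way by Evans and Gomes \cite{EG} in weak KAM theory. The proposition needs no hyperbolicity, and it holds with the same proof for flows.

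\begin{Proposition}\label{P:quad}
There is a compactly supported probability $\PP$ on $C^r(M)$ such that $\PP\{g\mid A_0+g\in\cG\}=1$ for every $A_0\in C^0(X)$.
\end{Proposition}

\begin{proof}
Let $e$ range over the real trigonometric basis $1$, $\cos(2\pi n\cdot x)$, $\sin(2\pi n\cdot x)$ of $\TT^N$. Write $\langle e\rangle=1+|n|$ and $a_e=\langle e\rangle^{-r-N-1}$. Let $\PP$ be the law of
$$
g=\sum_e t_e\,e,
$$
where the $t_e$ are independent and uniform in $[-a_e,a_e]$. The series converges in $C^r$ uniformly in $(t_e)$, so $\PP$ has compact support. Define
$$
Q_e(A)=\sup_{s>0}\frac{m(A+se)+m(A-se)-2m(A)}{s^2}.
$$
For any $A$, the function $b(t)=m(A+te)$ is convex and $1$-Lipschitz. Thus $b''$ is a positive measure of mass at most $2$, and
$$
b(t+s)+b(t-s)-2b(t)\le s\,b''\big((t-s,t+s)\big).
$$
By the Hardy--Littlewood maximal inequality, the set $\{t\mid Q_e(A+te)>R\}$ has length at most $C/R$, with $C$ an absolute constant. Conditioning on the other coefficients, we get
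$$
\PP\{Q_e(A_0+g)>R\}\le \frac{C}{a_eR}.
$$
So each $Q_e(A_0+g)$ is almost surely finite. For $R=\langle e\rangle^{r+2N+2}$ the right side is summable over $e$. By the Borel--Cantelli lemma, for almost every $g$ there is $C$ such that $A=A_0+g$ satisfies
$$
Q_e(A)\le C\langle e\rangle^{r+2N+2}\qquad\text{for all }e.
$$

Fix a maximizing measure $\mu$ for such an $A$. Let $\nu$ be invariant and put $D=m(A)-\int A\,d\nu$. For every real $s$,
$$
m(A+se)\ge m(A)-D+s\int e\,d\nu,\qquad m(A-se)\ge m(A)-s\int e\,d\mu .
$$
Adding these gives $s\int e\,d(\nu-\mu)\le D+Q_e(A)s^2$. Hence
$$
\Big|\int e\,d(\nu-\mu)\Big|\le2\sqrt{Q_e(A)D}\le C\langle e\rangle^{r/2+N+1}\sqrt D .
$$
The Fourier coefficients of $\varphi$ are at most $C\|\varphi\|_{C^k}\langle e\rangle^{-k}$, and $k-r/2-N-1>N$. Summing over $e$ gives \eqref{quad}.
\end{proof}

\section{Rauzy graphs and linear recurrence.}\label{graphs}

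Let $Y\subset\cA^I$ be an infinite minimal subshift on a finite alphabet $\cA$, with shift map $\sigma$. Let $\cL_n$ be the set of its words of length $n$, which we call \emph{legal}, and let $p(n)=\#\cL_n$. Recall that $p(n)>n$.

The \emph{Rauzy graph} $G_L$ has vertex set $\cL_L$ and edge set $\cL_{L+1}$. Each edge goes from its prefix to its suffix. Since $Y$ is minimal, $G_L$ is strongly connected. A path of length $n$ in $G_L$ is the same as a word of length $n+L$ whose subwords of length at most $L+1$ are legal. A closed path, always assumed to have positive length, defines a periodic sequence. For $L'\le L$, taking prefixes sends paths of $G_L$ to paths of $G_{L'}$ of the same length.

Let $\gir(L)$ be the length of the shortest closed path of $G_L$. Then $\gir(L)\le p(L)$. For a closed path $\gamma$ of $G_L$ and a word $w$ of length at most $L$, let $\fr_w(\gamma)$ be the proportion of the steps of $\gamma$ whose initial vertex begins with $w$. This is the frequency of $w$ in the periodic sequence.

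For an integer $\kappa\ge2$ consider the following condition:
\begin{itemize}
\item[$(\mathrm F_\kappa)$] For every $\ell\ge1$ and $w\in\cL_\ell$, the number $\fr_w(\gamma)$ is the same for all closed paths $\gamma$ of $G_{\kappa\ell}$.
\end{itemize}

\begin{Proposition}\label{P:LR}
If $Y$ satisfies $(\mathrm F_\kappa)$, then it is linearly recurrent and it factors onto an odometer with fibres of bounded cardinality.
\end{Proposition}

We assume $(\mathrm F_\kappa)$ in the rest of this section, and write $f_w$ for the common frequency of $w$. It is also the frequency of $w$ on all closed paths of $G_L$ with $L\ge\kappa|w|$. Some closed path contains $w$, so $f_w>0$. Thus \emph{every closed path of $G_{\kappa\ell}$ contains every word of $\cL_\ell$}. In particular,
\begin{equation}\label{pg}
p(\ell)\le\gir(\kappa\ell).
\end{equation}

The next two lemmas say that paths branch often, and that they take a long time to meet again.

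\begin{Lemma}\label{L:branch}
Every $v\in\cL_\ell$ is a prefix of at least two legal words of length $2\kappa^2\ell$.
\end{Lemma}

\begin{proof}
Suppose that there is only one such word $w$. Fix $y\in Y$, and let $i<j$ be two consecutive positions at which $v$ occurs in $y$. Then $w$ occurs at both positions. So the positions from $i$ to $j$ describe a closed path of $G_{2\kappa^2\ell}$. Let $\gamma$ be its image in $G_{\kappa\ell}$. It starts at the prefix of $w$ of length $\kappa\ell$.

Exactly one step of $\gamma$ begins with $v$. If $\gamma$ were not simple, it would split into two closed paths of $G_{\kappa\ell}$, and each of them would contain $v$. Hence $\gamma$ is simple.

The edges of $G_{\kappa\ell}$ are words of length $\kappa\ell+1\le2\kappa\ell$. Since $\gamma$ comes from a closed path of $G_{2\kappa^2\ell}$, it contains all of them. Thus the whole graph $G_{\kappa\ell}$ is one simple closed path. Then $Y$ is finite, a contradiction.
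\end{proof}

\begin{Lemma}\label{L:tree}
Let $L=2\kappa\ell$. Two distinct paths of $G_L$ which start at the same vertex and have lengths less than $\gir(\ell)$ end at distinct vertices.
\end{Lemma}

\begin{proof}
Let $\gamma,\gamma'$ have the same endpoints and lengths $n\le n'<\gir(\ell)$. For $w\in\cL_{\ell+1}$, let $N_w$ and $N'_w$ count their steps which begin with $w$. Close both paths by appending one and the same path. Since $L\ge\kappa(\ell+1)$, the word $w$ has frequency $f_w$ on both closed paths. Subtracting the two counts, we obtain
$$
N'_w-N_w=(n'-n)f_w .
$$
If $n'>n$, each of these integers is at least $1$. Summing over $w$ then gives $n'-n\ge p(\ell+1)\ge\gir(\ell)$, which is false. So $n'=n$, and $N'_w=N_w$ for all $w$.

The images of $\gamma$ and $\gamma'$ in $G_\ell$ therefore start at the same vertex and use the same edges. They repeat no vertex, because $n<\gir(\ell)$. Hence they coincide. So the two words of length $n+L$ given by $\gamma$ and $\gamma'$ have the same first $n$ letters. They also have the same last $L$ letters. Thus $\gamma=\gamma'$.
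\end{proof}

\begin{proof}[Proof of Proposition \ref{P:LR}]
{\bf Step one:} the ratio $a(\ell)=\gir(\ell)/\ell$ is bounded.

Put $L=2\kappa\ell$, $h=2\kappa^2L=4\kappa^3\ell$ and $J=\lfloor\gir(\ell)/h\rfloor$. By Lemma~\ref{L:branch}, at least two paths of length $h$ leave each vertex of $G_L$. So at least $2^{\lfloor n/h\rfloor}$ paths of length $n$ leave a given vertex. By Lemma~\ref{L:tree}, all these paths with $0\le n<Jh$ end at different vertices. Using \eqref{pg},
$$
\gir(2\kappa^2\ell)\ \ge\ p(L)\ \ge\ \sum_{n=0}^{Jh-1}2^{\lfloor n/h\rfloor}=h\,(2^J-1).
$$
Write $\theta=2\kappa^2$. If $J\ge1$, this gives $a(\theta\ell)\ge2\kappa(2^J-1)\ge2^{J+1}$. Therefore
\begin{equation}\label{tower}
a(\ell)\ge4\kappa^3\quad\Longrightarrow\quad a(\theta\ell)\ge2^{\,a(\ell)/(4\kappa^3)} .
\end{equation}
Choose $a_*\ge4\kappa^3$ such that $2^{a/(4\kappa^3)}\ge a^{\theta^2}$ for all $a\ge a_*$. Suppose that $a(\ell)\ge a_*$ for some $\ell$. Iterating \eqref{tower}, we get for all $j$
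$$
\theta^{2j}\log a_*\le\log a(\theta^j\ell)\le\log p(\theta^j\ell)\le\theta^j\ell\log\#\cA .
$$
This fails for large $j$. So $a(\ell)<a_*$ for all $\ell$, and by \eqref{pg},
\begin{equation}\label{lin}
p(\ell)\le a_*\kappa\,\ell .
\end{equation}

{\bf Step two:} linear recurrence.

A legal word of length $p(\kappa\ell)+\kappa\ell$ is a path of length $p(\kappa\ell)$ in $G_{\kappa\ell}$. It repeats a vertex, so it contains a closed path. Hence it contains all of $\cL_\ell$. By \eqref{lin}, its length is $O(\ell)$.

{\bf Step three:} the odometer.

Let $q_L$ be the greatest common divisor of the lengths of the closed paths of $G_L$. Then $q_L\mid q_{L+1}$. For $w\in\cL_\ell$, the number $nf_w$ is an integer whenever $n$ is the length of a closed path of $G_{\kappa\ell}$. So $q_{\kappa\ell}f_w$ is a positive integer. Summing over $w$ gives $q_{\kappa\ell}\ge p(\ell)>\ell$.

Since $G_L$ is strongly connected, there is a map $\pi_L:\cL_L\to\Z/q_L\Z$ which increases by $1$ along every edge. View it as a function of $y\in Y$ through the word $y_0\cdots y_{L-1}$, and normalize it to vanish at a fixed point of $Y$. By minimality, $\pi_{L+1}\equiv\pi_L$ modulo $q_L$. Thus $\pi=(\pi_L)$ is a factor map onto an odometer.

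To bound the fibres we may assume that $I=\Z$, since the two-sided subshift with the same words maps onto the one-sided one. Let $y^1,\dots,y^n$ be distinct points of one fibre. Choose $s$ such that any two of them differ somewhere in $[-s,s]$. Let $\ell>2s$ and $L=\kappa\ell$. Consider the $n\ell$ words
$$
y^j_{-i}\cdots y^j_{L-i-1},\qquad 1\le j\le n,\quad s\le i<s+\ell .
$$
Words with different $i$ have different values of $\pi_L$, because $q_L>\ell$. Words with the same $i$ and different $j$ are distinct, because they cover $[-s,s]$. By \eqref{lin}, $n\ell\le p(\kappa\ell)\le a_*\kappa^2\ell$. So $n\le a_*\kappa^2$.
\end{proof}

\section{Cohomology free subshifts.}\label{free}

Give $Y$ the metric $d(y,y')=2^{-\min\{|i|\,:\,y_i\ne y'_i\}}$. Let $[w]$ be the cylinder of the word $w$ at position $0$, and let $\|\cdot\|_\alpha$ be the $\alpha$-H\"older norm. Theorem~C follows from Proposition~\ref{P:LR} and the next result.

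\begin{Proposition}\label{P:equiv}
For an infinite minimal subshift $Y$ the following are equivalent.
\begin{itemize}
\item[{\rm[1]}] $Y$ is cohomology free.
\item[{\rm[2]}] $Y$ has a unique invariant probability $\mu$, and there are $C,a,b>0$ such that
\begin{equation}\label{star}
|\fr_w(\gamma)-\mu[w]|\le Ce^{a\ell-bL}
\end{equation}
whenever $L\ge2\ell$, $w\in\cL_\ell$ and $\gamma$ is a closed path of $G_L$.
\item[{\rm[3]}] $Y$ satisfies $(\mathrm F_\kappa)$ for some $\kappa$.
\item[{\rm[4]}] For each $\alpha\in(0,1]$ there are $\beta,C>0$ such that every $\alpha$-H\"older function $F$ equals $u\circ\sigma-u+c$, with $c$ constant and $\|u\|_\beta\le C\|F\|_\alpha$.
\end{itemize}
\end{Proposition}

We need the short cycles of Bressaud and Quas \cite{BQ}. We recall the argument.

\begin{Lemma}\label{L:BQ}
$\log\gir(L)=o(L)$.
\end{Lemma}

\begin{proof}
Let $h$ be the topological entropy of $Y$, so that $p(n)\ge e^{hn}$ and $p(n)=e^{hn+o(n)}$. Suppose that $\gir(L)>2nL$. Cut a legal word of length $(n+1)L$ into $n+1$ blocks of length $L$. The blocks are distinct. Two blocks cannot appear in opposite orders in two such words, since this would give a closed path of length at most $2nL$. So the word is determined by its set of blocks, and
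$$
e^{h(n+1)L}\le\binom{p(L)}{n+1}\le\Big(\frac{e\,p(L)}{n+1}\Big)^{n+1}.
$$
This is false for $n=\lfloor e\,p(L)e^{-hL}\rfloor$. Hence $\gir(L)\le2eL\,p(L)e^{-hL}=e^{o(L)}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:equiv}]
[1]$\Rightarrow$[2]. All invariant probabilities agree on Lipschitz functions, so there is only one, $\mu$. Let $E_j$ be the set of Lipschitz functions $F$ such that $F-\int F\,d\mu=u\circ\sigma-u$ for some $u$ with $\|u\|_{1/j}\le j$. These sets are convex and symmetric, and they are closed by the Arzel\`a--Ascoli theorem. They cover the Banach space of Lipschitz functions. By Baire's theorem, one of them contains a ball around $0$. So there are $\beta,C>0$ such that for all $\ell$ and $w\in\cL_\ell$,
$$
1_{[w]}-\mu[w]=u\circ\sigma-u,\qquad\|u\|_\beta\le C2^\ell .
$$
Let $\gamma$ have length $n$, and let $y$ be its periodic sequence. For $i\in\Z/n\Z$ choose $y^i\in Y$ which agrees with $\sigma^iy$ at all positions $j\in I$ with $|j|\le L/2$. Then $d(\sigma y^i,y^{i+1})\le C2^{-L/2}$, and
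$$
|\fr_w(\gamma)-\mu[w]|=\Big|\frac1n\sum_i\big[u(\sigma y^i)-u(y^{i+1})\big]\Big|\le C\,2^{\ell-\beta L/2}.
$$

[2]$\Rightarrow$[3]. Choose an integer $\kappa\ge2$ with $e^{a-b\kappa}\le(2\#\cA)^{-1}$. For $L=\kappa\ell$, the right side of \eqref{star} is at most $C(2\#\cA)^{-\ell}$.

We first show that $Y$ has zero entropy. By Lemma~\ref{L:BQ}, a shortest closed path of $G_{\kappa\ell}$ contains only $e^{o(\ell)}$ words of length $\ell$. By \eqref{star}, the remaining words have total $\mu$-measure at most $C2^{-\ell}$. So $\mu$ has zero entropy, by the Shannon--McMillan--Breiman theorem. Since $\mu$ is the only invariant probability, the variational principle gives $p(n)=e^{o(n)}$.

Now let $\gamma,\gamma'$ be simple closed paths of $G_{\kappa\ell}$, and let $w\in\cL_\ell$. The numbers $\fr_w(\gamma)$ and $\fr_w(\gamma')$ are rationals with denominators at most $p(\kappa\ell)$. By \eqref{star}, they differ by less than $p(\kappa\ell)^{-2}$ once $\ell\ge\ell_0$, for some $\ell_0$. So they are equal. Every closed path decomposes into simple ones, so the condition in $(\mathrm F_\kappa)$ holds for $\ell\ge\ell_0$. The frequencies of words of length $\ell_0$ determine those of shorter words. Hence $(\mathrm F_{\kappa\ell_0})$ holds.

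[3]$\Rightarrow$[4]. Write $F=\sum_{\ell\ge0}F_\ell$, where $F_\ell$ depends only on the coordinates $|i|\le\ell$ and $\sup|F_\ell|\le C2^{-\alpha\ell}\|F\|_\alpha$. Let $L=\kappa(2\ell+1)$, and regard $F_\ell$ as a function of the first letters of an edge of $G_L$. By $(\mathrm F_\kappa)$ it has the same average $c_\ell$ on all closed paths. Since $G_L$ is strongly connected, $F_\ell-c_\ell$ is the increment along edges of a function on the vertices. Thus
$$
F_\ell-c_\ell=u_\ell\circ\sigma-u_\ell,
$$
where $u_\ell$ depends only on the coordinates $|i|\le L$. Normalize $u_\ell$ to vanish at one vertex. Then by \eqref{lin},
$$
\sup|u_\ell|\le2p(L)\sup|F_\ell|\le C(\ell+1)2^{-\alpha\ell}\|F\|_\alpha .
$$
Put $u=\sum u_\ell$ and $c=\sum c_\ell$. If two points agree for $|i|\le n$, only the terms with $\kappa(2\ell+1)>n$ can distinguish them. These terms contribute at most $C2^{-\alpha n/(4\kappa)}\|F\|_\alpha$. So [4] holds with $\beta=\alpha/(4\kappa)$.

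The implication [4]$\Rightarrow$[1] is immediate.
\end{proof}

\section{Shadowing and the coboundary property.}\label{shadow}

Let $(X,T)$ be hyperbolic. The first lemma is a form of the coboundary property of \cite{CLT}. We give a proof, along the lines of Liv\v sic's theorem, which uses only orbits near the support of the measure. This will be needed for flows.

We use Atkinson's recurrence theorem \cite{A} in the following form (see also \cite{M2,CLT}). If $\mu$ is ergodic, $B$ is continuous and $\int B\,d\mu=0$, then for $\mu$-almost every $x$ there are times $n_j\to\infty$ with $T^{n_j}x\to x$ and $S_{n_j}B(x)\to0$. Here $S_nB=\sum_{i=0}^{n-1}B\circ T^i$.

\begin{Lemma}\label{L:cob}
Let $B$ be H\"older, with nonpositive sum on every periodic orbit. Let $\mu$ be ergodic, with $\int B\,d\mu=0$. Then $B=u\circ T-u$ on $\supp\mu$, with $u$ H\"older.
\end{Lemma}

\begin{proof}
Let $B$ have exponent $\alpha$. Let $y\in\supp\mu$ and $n\ge1$, and suppose that $\delta=d(y,T^ny)$ is small. By (H2) there is $z=T^nz$ with $d(T^iz,T^iy)\le C\delta$ for $0\le i<n$. By (H1) this distance is also at most $C\lambda^{\min(i,n-1-i)}$. So it is at most the geometric mean of these two bounds. Since $S_nB(z)\le0$, we get
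\begin{equation}\label{upper}
S_nB(y)\le C\,d(y,T^ny)^{\alpha/2}.
\end{equation}

Choose $x\in\supp\mu$ as in Atkinson's theorem, with forward orbit dense in $\supp\mu$. Every point $y=T^ix$ also satisfies $T^{n_j}y\to y$ and $S_{n_j}B(y)\to0$. Suppose that $d(y,T^ny)$ is small, and write
$$
S_{n_j}B(y)=S_nB(y)+S_{n_j-n}B(T^ny).
$$
Apply \eqref{upper} to the last term and let $j\to\infty$. This gives $S_nB(y)\ge-C\,d(y,T^ny)^{\alpha/2}$. Together with \eqref{upper}, it shows that $u(T^ix)=S_iB(x)$ is well defined, and is $\alpha/2$-H\"older at small distances on the orbit of $x$. Its continuous extension to $\supp\mu$ is the required function.
\end{proof}

Fix $\Lambda>1$ larger than the Lipschitz constant of $T$, and also larger than that of $T^{-1}$ if $I=\Z$.

\begin{Lemma}\label{L:code}
Every minimal set $K\subset X$ is conjugate to a subshift $Y\subset\cA^I$, in such a way that for some $C,\eta>0$:
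\begin{itemize}
\item[{\rm[1]}] points whose codes agree for $|i|\le n$ are at distance at most $C\lambda^n$;
\item[{\rm[2]}] points whose codes differ at some $|i|\le n$ are at distance at least $\eta\Lambda^{-n}$.
\end{itemize}
In particular, the conjugacy and its inverse are H\"older.
\end{Lemma}

\begin{proof}
We first check that $K$ is totally disconnected. Ma\~n\'e \cite{M1} proved that minimal sets of expansive homeomorphisms of compact metric spaces are totally disconnected. This covers the case $I=\Z$.

Let $I=\N$. The inverse limit $\widehat K\subset K^\N$ of $T|_K$ is minimal and expansive, so it is totally disconnected. Suppose that $K$ contains a nontrivial continuum. Then it contains nontrivial continua $E_j$ with diameters tending to $0$. By (H1) there are $n_j$ such that $T^{n_j}E_j$ has diameter greater than $\rho$, and $n_j\to\infty$ by continuity. The sets
$$
\{(T^{n_j}x,T^{n_j-1}x,\dots,Tx,x,x,\dots)\mid x\in E_j\}\subset K^\N
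$$
are continua. A Hausdorff limit of a subsequence is a nontrivial continuum in $\widehat K$, a contradiction.

Now partition $K$ into finitely many closed and open sets of diameter at most $\rho$. Let $\eta>0$ be a lower bound for their mutual distances, and code points by their itineraries. Then [1] follows from (H1), and [2] from the choice of $\Lambda$.
\end{proof}

\section{Maximizing measures for prevalent potentials.}\label{main}

\begin{proof}[Proof of Theorems A and B{\rm[1]}]
Take $\PP$ from Proposition~\ref{P:quad}. It is enough to prove the conclusions for every H\"older function $A\in\cG$. Since $\cG$ is Borel, this also gives prevalence.

Let $\mu$ be the unique maximizing measure of $A$, and put $K=\supp\mu$. By uniqueness, $\mu$ is ergodic. By Lemma~\ref{L:cob},
\begin{equation}\label{cob}
A-m(A)=u\circ T-u\qquad\text{on }K,
\end{equation}
where $A$ and $u$ are both $\beta$-H\"older for some $\beta\in(0,1]$. Every invariant probability on $K$ is thus maximizing, and so equals $\mu$. Since $\mu$ has full support in $K$, the set $K$ is minimal. If $K$ is finite there is nothing more to prove. Otherwise identify $K$ with the subshift $Y$ of Lemma~\ref{L:code}. We shall verify \eqref{star}.

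Let $L\ge2\ell$. Let $\gamma$ be a closed path of $G_L$ of length $n$, and let $y$ be its periodic sequence. For $i\in\Z/n\Z$ choose $x_i\in K$ whose code agrees with $\sigma^iy$ at all positions $j\in I$ with $|j|\le L/2$. Suppose that $L$ is large. By Lemma~\ref{L:code}[1] and (H2), there is $z=T^nz$ with
$$
d(Tx_i,x_{i+1})\le\delta,\qquad d(T^iz,x_i)\le\delta,\qquad\text{where }\delta=C\lambda^{L/2}.
$$
Let $\nu$ be the invariant probability on the orbit of $z$. By \eqref{cob},
\begin{equation}\label{cost}
m(A)-\int A\,d\nu=\frac1n\sum_i\big[u(x_{i+1})-u(Tx_i)+A(x_i)-A(T^iz)\big]\le C\delta^\beta .
\end{equation}

Put $\varepsilon=\eta\Lambda^{-\ell}$. Distinct cylinders of length $\ell$ in $K$ are at distance at least $\varepsilon$. Let $w\in\cL_\ell$. By mollifying the indicator of the $\varepsilon/2$-neighbourhood of $[w]$ in $\TT^N$, we get a function $\varphi_w$ with $\|\varphi_w\|_{C^k}\le C\Lambda^{k\ell}$. It equals $1$ within distance $\varepsilon/3$ of $[w]$, and $0$ within distance $\varepsilon/3$ of $K\setminus[w]$. If $\delta<\varepsilon/3$, then
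$$
\int\varphi_w\,d\nu=\fr_w(\gamma),\qquad\int\varphi_w\,d\mu=\mu[w].
$$
In this case \eqref{quad} and \eqref{cost} give
\begin{equation}\label{final}
|\fr_w(\gamma)-\mu[w]|\le C\,\Lambda^{k\ell}\lambda^{\beta L/4}.
\end{equation}
If $\delta\ge\varepsilon/3$, or if $L$ is too small for (H2) to apply, then $\Lambda^{k\ell}\lambda^{\beta L/4}$ is bounded below by a positive constant. So \eqref{final} holds in all cases after increasing $C$.

This is condition [2] of Proposition~\ref{P:equiv}. Hence $Y$ is cohomology free, and so is $K$, because the conjugacy is H\"older in both directions. This proves Theorem~B[1]. Theorem~A[1] now follows from Theorem~C.

Finally, by \eqref{lin}, the graph $G_L$ has a closed path of length at most $CL$. By \eqref{cost}, the corresponding periodic orbit has average at least $m(A)-C\lambda^{\beta L/2}$. This is Theorem~A[2].
\end{proof}

\section{Stable maximizing measures.}\label{locked}

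\begin{proof}[Proof of Theorem B{\rm[2]}]
Let $K$ be cohomology free, with invariant probability $\mu$. There are $\beta\in(0,1]$ and $C$ such that every Lipschitz function $g$ satisfies
$$
g=u\circ T-u+\int g\,d\mu\quad\text{on }K,\qquad\|u\|_\beta\le C\|g\|_{\rm Lip}.
$$
This is clear if $K$ is finite. Otherwise it follows from Lemma~\ref{L:code} and Proposition~\ref{P:equiv}[4]. Extend $u$ to $X$ with the same H\"older constant. The function $g-u\circ T+u-\int g\,d\mu$ vanishes on $K$, and its $\beta$-H\"older constant is at most $C\|g\|_{\rm Lip}$.

Put $A_0(x)=-d(x,K)^\beta$. If $\|g\|_{\rm Lip}$ is small, then every invariant probability $\nu$ satisfies
$$
\int(A_0+g)\,d\nu\le\int(A_0+g)\,d\mu-\frac12\int d(x,K)^\beta\,d\nu .
$$
So every maximizing measure is carried by $K$, and therefore equals $\mu$.
\end{proof}

\begin{proof}[Proof of Theorem B{\rm[3]}]
Let $Y$ be the minimal subshift of the primitive substitution
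$$
\zeta(0)=0011,\qquad\zeta(1)=0101 .
$$
The word $111$ is not legal, and $00$ occurs only at the start of a block $\zeta(0)$. So every legal word of length $16$ contains $00$, and all occurrences of $00$ in a legal word are congruent modulo $4$.

Let $L\ge32$ be a multiple of $4$, and let $y$ be a periodic sequence whose subwords of length $L$ are legal. The occurrences of $00$ cut $y$ into blocks in a unique way. So its period is a multiple of $4$, and $y$ is a shift of $\zeta(y')$, where $y'$ is periodic and its subwords of length $L/4$ are legal. For $L=8\cdot4^n$ we can repeat this $n$ times. Then the period of $y$ is a multiple of $4^n$, and $y$ is a shift of some $\zeta^n(y'')$. In particular $Y$ has no periodic point.

Each letter has frequency $1/2$ in $\zeta(y'')$. Since both blocks begin with $0$, this determines the frequencies of the words of length $2$ in $\zeta^2(y'')$. These in turn determine the frequencies of the words of length at most $4^{n-2}$ in $y$. So $Y$ satisfies $(\mathrm F_{512})$, and it is cohomology free by Proposition~\ref{P:equiv}.

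The two-sided version of $Y$ embeds in the horseshoe. The one-sided version embeds in the circle by binary expansions, because no point of $Y$ is eventually constant. Conjugacies between subshifts are sliding block codes, hence Lipschitz. So by Lemma~\ref{L:code} these copies of $Y$ are cohomology free.
\end{proof}

\section{Axiom A flows.}\label{flows}

We use two results of Bowen \cite{Bo} on a basic set of an Axiom~A flow which is not an equilibrium. It is a finite-to-one H\"older factor of a suspension, with H\"older roof, of a subshift of finite type. Its minimal subsets are one-dimensional.

\begin{proof}[Proof of Theorem A1]
By Proposition~\ref{P:quad} for flows, it is enough to treat a H\"older function $A$ which satisfies \eqref{quad}. Subtract a constant so that $m(A)=0$. The unique maximizing measure $\mu$ is ergodic, so $K=\supp\mu$ lies in one basic set. Assume that $K$ is neither an equilibrium nor a closed orbit.

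{\bf Step one:} $K$ is minimal and uniquely ergodic.

Lift $\mu$ to an ergodic measure of Bowen's suspension. Its support projects onto $K$. Integrating the lift of $A$ from the base to the roof gives a H\"older function on the subshift of finite type. This function and the base measure satisfy the hypotheses of Lemma~\ref{L:cob}. So the integrals $\int_0^tA(\phi_sx)\,ds$ are uniformly bounded for $x\in K$ and $t\ge0$. Every invariant probability on $K$ is therefore maximizing, and the claim follows as in \S\ref{main}.

{\bf Step two:} a cross-section.

Let $D$ be a small smooth open disc, transverse to the flow, through a point of $K$. Locally $K$ is the product of $K\cap D$ and an interval. Since $K$ is one-dimensional, $K\cap D$ is zero-dimensional. So we can choose an open set $S\subset D$, with compact closure in $D$, such that $K_0=K\cap S=K\cap\overline S$ is nonempty. By minimality, every orbit of $K$ crosses $K_0$.

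The first return time $\tau$ to $S$ and the return map $T$ are smooth in a neighbourhood of $K_0$. The set $K_0$ is a minimal hyperbolic set of $T$, with a unique invariant probability $\mu_0$. So (H1) holds for orbits near $K_0$. Periodic pseudo-orbits in $K_0$ are shadowed as in (H2) by periodic orbits of $T$ near $K_0$, which are closed orbits of the flow.

The function $B(x)=\int_0^{\tau(x)}A(\phi_sx)\,ds$ is H\"older. It has nonpositive sums on these periodic orbits, and $\int B\,d\mu_0=0$. Thus the proofs of Lemmas \ref{L:cob} and \ref{L:code} apply to $T$, $B$ and $K_0$. We obtain a subshift $Y$ conjugate to $K_0$.

{\bf Step three:} the estimate \eqref{star}.

Let $\gamma$ be a closed path of $G_L$, with $L$ large. As in \S\ref{main}, it gives a periodic measure $\nu_0$ of $T$ with $-\int B\,d\nu_0\le C\delta^\beta$, where $\delta=C\lambda^{L/2}$. Since $\tau$ is bounded below, the probability $\nu$ on the corresponding closed orbit satisfies $-\int A\,d\nu\le C\delta^\beta$.

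Fix a smooth function $\chi$ of integral $1$, supported in a short time interval. For a smooth function $\varphi$ with compact support in $S$, define $\widehat\varphi(\phi_tx)=\chi(t)\varphi(x)$ in the flow box over $S$, and $\widehat\varphi=0$ elsewhere in $M$. It extends to $\TT^N$ with $\|\widehat\varphi\|_{C^k}\le C\|\varphi\|_{C^k}$. Applying \eqref{quad} to $\widehat\varphi$ gives
$$
\left|\frac{\int\varphi\,d\nu_0}{\int\tau\,d\nu_0}-\frac{\int\varphi\,d\mu_0}{\int\tau\,d\mu_0}\right|\le C\|\varphi\|_{C^k}\,\delta^{\beta/2}.
$$
First take a fixed $\varphi=\psi$ which equals $1$ near $K_0$. Since $\tau$ is bounded above, the two denominators differ by at most $C\delta^{\beta/2}$. Hence for every $\varphi$,
$$
\Big|\int\varphi\,d\nu_0-\int\varphi\,d\mu_0\Big|\le C\|\varphi\|_{C^k}\,\delta^{\beta/2}.
$$
Taking $\varphi=\psi\varphi_w$, with $\varphi_w$ as in \S\ref{main}, we obtain \eqref{final} for $Y$ and $\mu_0$. By Proposition~\ref{P:equiv}, $Y$ is cohomology free. The set $K$ is the suspension of $Y$ with roof $\tau$.
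\end{proof}

\end{document}
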